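# Spectral resolution and conformal bootstrap for Toda conformal field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectrum of the probabilistic Toda conformal field theory of an arbitrary complex simple Lie algebra, for every subcritical coupling. We construct all the currents of the W-algebra inside the path integral. We then prove that the Hilbert space is a multiplicity-free direct integral, over a Weyl chamber, of irreducible modules for two copies of this algebra. The eigenstates are analytic continuations of disc amplitudes, and the scattering matrix is diagonal, equal to a product of Liouville reflection coefficients. For $\mathfrak{sl}_N$ we deduce the bootstrap formula for four-point functions with two semi-degenerate fields, which are those of the AGT–Wyllard correspondence.

## 1. Introduction

A two-dimensional conformal field theory is expected to be determined by its three-point functions and by its spectrum, that is, the decomposition of its Hilbert space under the symmetry algebra. The conformal bootstrap [BPZ] rebuilds the other correlation functions from these data. When the theory is defined by a path integral, the spectrum cannot be postulated: the Hamiltonian has to be diagonalised.

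For Liouville theory this programme has been carried out. The path integral was constructed in [DKRV], the three-point functions were computed in [KRV], and the spectrum was found in [GKRV1, BGKRV]. The bootstrap followed on closed surfaces [GKRV1, GKRV2] and, in the recent work of Guillarmou, Rhodes and Wu [GRW], on surfaces with boundary.

Liouville theory is the rank one member of the family of Toda theories. Let $\mathfrak g$ be a complex simple Lie algebra of rank $r$. Its simple roots $e_1,\dots,e_r$ span a Euclidean space $\mathfrak a$, in which long roots have squared length $2$. The Toda field takes values in $\mathfrak a$ and has the action
$$S(\phi,g)=\frac1{4\pi}\int\Big(|d\phi|_g^2+K_g\,Q\cdot\phi+4\pi\sum_{i=1}^r\mu_ie^{\gamma e_i\cdot\phi}\Big)\,d\mathrm v_g .$$
Here $\gamma\in(0,\sqrt2)$, $\mu_i>0$, and $Q$ is defined by $Q\cdot e_i=\frac2\gamma+\frac\gamma2|e_i|^2$. This range of $\gamma$ corresponds to the whole Liouville range $(0,2)$. The field $V_\alpha=e^{\alpha\cdot\phi}$ has weight $\Delta_\alpha=\frac\alpha2\cdot(Q-\frac\alpha2)$. In physics the theory is symmetric under the W-algebra of $\mathfrak g$ [Za1, FLu], and its spectrum consists of the modules with $\alpha\in Q+i\mathfrak a$, taken modulo the Weyl group. This prediction is the starting point of the Toda bootstrap [FL1] and of its relation to gauge theory [AGT, Wy].

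The Toda path integral was constructed by Cerclé, Rhodes and Vargas [CRV]. For $\mathfrak{sl}_3$, Ward identities were proved in [CH, CHu]. Cerclé gave a probabilistic meaning to the reflection coefficients [Ce1], and proved the Fateev–Litvinov three-point formula for $\mathfrak{sl}_3$ when $\gamma\geq1$ [Ce2]. The free field theory with W-symmetry is treated in [Ce3]. The analysis of the Hamiltonian and the bootstrap are posed as open problems in [Ce2, §1.3.2], already for $\mathfrak{sl}_3$.

There are two obstacles. First, the scattering theory of [GKRV1], and its abstract version in [GRW, Appendix B], concern a zero mode with values in $\mathbb R$. They continue the resolvent by Fredholm theory, using that the interaction takes place in a compact region. For $r\geq2$ the interaction takes place along the unbounded walls of a Weyl chamber, as in a many-body problem. Second, the modules cannot be identified without all the higher spin currents, whose spin reaches $30$ for $E_8$. We overcome both obstacles for every $\mathfrak g$.

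### 1.1. Statement of the main results

Let $\mathcal C=\{c\in\mathfrak a: e_i\cdot c<0\ \text{for all } i\}$. The following objects are defined in Sections 2 and 3:

- the Hilbert space $\mathcal H$, made of functions of a field $c+\varphi$ on the circle with zero mode $c\in\mathfrak a$, and the Hamiltonian $\mathbf H$;
- the W-algebra $\mathcal W$, its Fock modules $\mathcal F^\alpha$, and their antiholomorphic copies $\widetilde{\mathcal F}^\alpha$;
- for $\lambda\in\mathcal C$, the state $\Psi_\lambda$ given by the path integral on the unit disc with $V_{Q+\lambda}$ inserted at the centre.

Descendants are indexed by $r$-tuples $\nu$ of Young diagrams, and $F_p(\nu,\nu')$ is their Gram matrix in $\mathcal F^{Q+ip}$. Scalar products are antilinear in the first variable.

Write $e^\vee=2e/|e|^2$ and $\ell(x)=\Gamma(x)/\Gamma(1-x)$, and let $(\omega_i^\vee)$ be the basis dual to $(e_i)$. For $\sigma$ in the Weyl group set $R_\sigma(\lambda)=\det(\sigma)A(\sigma\lambda)/A(\lambda)$, where
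$$A(\lambda)=\prod_{i=1}^r\Big(\pi\mu_i\,\ell\big(\tfrac{\gamma^2|e_i|^2}4\big)\Big)^{\lambda\cdot\omega_i^\vee/\gamma}\prod_{e>0}\Gamma\big(1-\tfrac\gamma2\lambda\cdot e\big)\,\Gamma\big(1-\tfrac1\gamma\lambda\cdot e^\vee\big).$$
The last product runs over positive roots. These are the reflection coefficients predicted in [AFKRY, ABFKR]. Let $\sigma_*$ be the longest element of the Weyl group.

**Theorem 1.1 (Spectral resolution).** *Let $\mathfrak g$ be any complex simple Lie algebra, $\gamma\in(0,\sqrt2)$ and $\mu_1,\dots,\mu_r>0$.*

*(i) Each $W\in\mathcal W$ defines a holomorphic current in the Toda path integral, and this current satisfies the local Ward identities (4.4). Its modes $\mathbf W_n$, and their antiholomorphic counterparts $\widetilde{\mathbf W}_n$, act on the states of bounded energy.*

*(ii) There is a unitary isomorphism*
$$\mathcal H\simeq\int_{\mathcal C}^{\oplus}\mathcal F^{Q+ip}\,\widehat\otimes\,\widetilde{\mathcal F}^{Q+ip}\,\frac{dp}{(2\pi)^r}$$
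*which intertwines all these modes and carries $\mathbf H$ to $L_0+\widetilde L_0$. Outside a null set of $p$, the fibres are irreducible and pairwise inequivalent. In particular $\mathbf H$ has purely absolutely continuous spectrum $[\frac12|Q|^2,\infty)$.*

*(iii) The states $\Psi_{\lambda,\nu,\tilde\nu}=\mathbf W_{-\nu}\widetilde{\mathbf W}_{-\tilde\nu}\Psi_\lambda$ continue analytically along the set*
$$\{zp:\ p\in\mathcal C,\ \operatorname{Re}z\geq0,\ z\neq0\}.$$
*Near each point $\lambda$ of this set they are holomorphic with values in $e^{\beta|c|}\mathcal H$, for any $\beta>|\operatorname{Re}\lambda|$. For $u,u'\in e^{-\beta|c|}\mathcal H$ with $\beta>0$,*
$$\langle u,u'\rangle=\int_{\mathcal C}\sum_{\nu,\nu',\tilde\nu,\tilde\nu'}\langle u,\Psi_{ip,\nu,\tilde\nu}\rangle\,F_p^{-1}(\nu,\nu')F_p^{-1}(\tilde\nu,\tilde\nu')\,\langle\Psi_{ip,\nu',\tilde\nu'},u'\rangle\,\frac{dp}{(2\pi)^r},\tag{1.1}$$
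*the sum being taken level by level.*

*(iv) The scattering matrix is diagonal: $\Psi_{ip,\nu,\tilde\nu}=R_{\sigma_*}(ip)\,\Psi_{i\sigma_*p,\nu,\tilde\nu}$ for all $p\in\pm\mathcal C$.*

Call a pair $(\alpha_1,\alpha_2)$ *admissible* if $\alpha_1,\alpha_2\in Q+\mathcal C$ and $\alpha_1+\alpha_2-Q$ is a combination of the simple roots with strictly positive coefficients. In rank one this is the hypothesis of [GKRV1]. For every $\mathfrak g$, Theorem 1.1 expresses the four-point function of two admissible pairs through three-point functions of descendants (Proposition 6.1). In general the Ward identities do not reduce these to a single structure constant.

They do so for $\mathfrak{sl}_N$ when one weight is *semi-degenerate*, meaning a real multiple of the fundamental weight $\omega_1$ or $\omega_{N-1}$. Admissible pairs of this kind exist: take $\alpha_2=\kappa\omega_1$ with $0<\kappa<\gamma+2/\gamma$, and $\alpha_1$ close to $Q$. Let $C(\alpha_1,\alpha_2,\alpha)$ be the probabilistic structure constant, continued analytically in $\alpha$ by Theorem 1.1(iii).

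**Theorem 1.2 (Conformal bootstrap).** *Let $\mathfrak g=\mathfrak{sl}_N$ and $\gamma\in(0,\sqrt2)$. Assume that $(\alpha_1,\alpha_2)$ and $(\alpha_4,\alpha_3)$ are admissible and that $\alpha_2,\alpha_3$ are semi-degenerate. For almost every $p$, the W-conformal block $\mathcal B_p(z)$ defined in (6.5) converges for $|z|<1$. For $0<|z|<1$,*
$$\begin{aligned}&\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle\\&\quad=\int_{\mathcal C}C(\alpha_1,\alpha_2,Q-ip)\,C(\alpha_4,\alpha_3,Q+ip)\,|z|^{2(\Delta_{Q+ip}-\Delta_{\alpha_1}-\Delta_{\alpha_2})}\,\mathcal B_p(z)\mathcal B_p(\bar z)\,\frac{dp}{(2\pi)^{N-1}},\end{aligned}$$
*and the integral converges absolutely.*

For $N=3$ and $\gamma\in[1,\sqrt2)$, the constant $C$ is given by the Fateev–Litvinov formula [Ce2], up to the normalisation of the zero mode. The right-hand side is then completely explicit.

### 1.2. Method and sources

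The proof rests on three observations.

*Spin bounds the energy from below.* This allows chiral descendants to be inserted anywhere in the Seiberg domain, including descendants of the identity. It also shows that the derivative $\bar\partial W$ is given exactly by the screening operators. Zamolodchikov's perturbative criterion for conserved currents [Za2] thus holds non-perturbatively, with no explicit formula for $W$. Building eigenstates as large time limits of the semigroup is an idea of [GKRV1].

*The potential is repulsive.* The commutator of $\mathbf H$ with a translation of the zero mode is used in [GKRV1, GRW] to exclude eigenvalues. Following Kato [Ka] and Lavine [La], we extract from it a decay estimate in time. Comparison with free waves that are odd under the Weyl group then gives asymptotic completeness.

*Higher charges force factorised scattering.* They allow a wave packet to be displaced until it meets the walls one at a time. We make this argument of Shankar, Witten and Parke [SW, Pa] rigorous. Each bounce is computed by the Liouville reflection formula of [BGKRV], the only exact solution that we use.

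### 1.3. Further directions

We do not continue $\Psi_\lambda$ to the whole of $\mathfrak a\otimes\mathbb C$, and we prove the reflection relation only for $\sigma_*$. Higher genus and surfaces with boundary are also left aside. By analogy with [GKRV2, GRW], Theorem 1.1 is the input that they require along interior cutting circles.

## 2. Background and notations

Put $a_i=\gamma e_i$, so that $|a_i|<2$ and $Q\cdot a_i=2+\frac12|a_i|^2$. The dot product is extended bilinearly to complex vectors. We use throughout
$$m(c)=\max_ia_i\cdot c,\qquad\vartheta=\min(1,e^{m}),\qquad\eta=\min(1,e^{-m}),\qquad E_\lambda=2\Delta_{Q+\lambda}=\tfrac12(|Q|^2-\lambda\cdot\lambda).$$
The vectors $-Q$ and $a_i-Q$ lie in $\mathcal C=\{m<0\}$. They satisfy $E_{-Q}=0$ and $E_{a_i-Q}=2$.

### 2.1. Free field and amplitudes

Let $X$ be the $\mathfrak a$-valued Gaussian free field on the closed unit disc, with independent coordinates of covariance $-\log|x-y|$. Let $\phi=c+X$, and denote circle averages by $\phi_\epsilon$. On $\mathbb D$ define the Gaussian multiplicative chaos measures
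$$M_i=\lim_{\epsilon\to0}\epsilon^{|a_i|^2/2}e^{a_i\cdot\phi_\epsilon(x)}d^2x,\qquad M=\sum_i\mu_iM_i .$$
The $M_i$-mass of a disc has finite moments of every order in $(-\infty,4/|a_i|^2)$; see [RV].

For a disc $D=B(z,\rho)\subset\mathbb D$, write
$$\phi(z+\rho e^{i\theta})+Q\log\rho=c_D+\sum_{n\neq0}\varphi_{D,n}e^{in\theta}.$$
The law $\mathbb P_{\mathbb T}$ of $\varphi_D$ does not depend on $D$. Under it, the coordinates of the $\varphi_n=\overline{\varphi_{-n}}$, $n\geq1$, are independent complex Gaussians of variance $1/2n$. The vector $c_D$ is independent of $\varphi_D$, and is Gaussian with mean $c+Q\log\rho$ and covariance $\log(1/\rho)\,\mathrm{Id}$. We write $\varphi=\varphi_{\mathbb D}$, and $\mathbb E_\varphi$ for conditional expectation given $\varphi$. Set
$$\mathfrak F=L^2(\mathbb P_{\mathbb T}),\qquad\mathcal H=L^2(\mathfrak a,dc;\mathfrak F).$$

A *state* is a function $u(c,\varphi)$. Its insertion in $D$ is the random variable $u[D]=e^{Q\cdot c_D}u(c_D,\varphi_D)$. For discs with disjoint closures in $\mathbb D$, define the amplitude
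$$\mathcal A(u_1,D_1;\dots;u_k,D_k)=e^{-Q\cdot c}\,\mathbb E_\varphi\Big[\prod_ju_j[D_j]\;e^{-M(\mathbb D\setminus\bigcup_jD_j)}\Big].\tag{2.1}$$
It is again a state. The measure $M$ is covariant under $\phi\mapsto\phi(z+\rho\,\cdot)+Q\log\rho$. The Markov property of $X$ therefore gives the **gluing rule**: the insertions lying in a disc $D$ may be replaced by the insertion in $D$ of a single state, namely their amplitude after $D$ has been rescaled to $\mathbb D$.

### 2.2. The W-algebra and its Fock modules

Let $\mathcal F=\bigoplus_l\mathcal F_l$ be the space of polynomials in the coordinates of the $\varphi_n$, $n\geq1$, where $\varphi_n$ has level $n$. Let $\widetilde{\mathcal F}$ be the same space in the variables $\varphi_{-n}$. Wick products identify $\mathfrak F$ with the completion of $\mathcal F\otimes\widetilde{\mathcal F}$.

Let $\mathbf P$ act on $\mathcal F_l\otimes\widetilde{\mathcal F}_{\tilde l}$ by $l+\tilde l$. The rotation $\varphi_n\mapsto e^{in\theta}\varphi_n$ acts there by $e^{is\theta}$, where $s=l-\tilde l$ is the *spin*. Thus $\mathbf P\geq|s|$ on vectors of spin $s$. For $s\geq0$, equality holds exactly on $\mathcal F_s$.

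For $\alpha\in\mathfrak a\otimes\mathbb C$, the Fock module $\mathcal F^\alpha$ is $\mathcal F$ equipped with the field
$$J(z)=\sum_{n\geq1}n\varphi_nz^{n-1}-\frac\alpha{2z}-\frac12\sum_{n\geq1}z^{-n-1}\partial_{\varphi_n}.$$
Given $W\in\mathcal F_s$, substitute $\partial^{n-1}J(z)/n!$ for $\varphi_n$ and take the normal ordering. The result is a field $\sum_nW_nz^{-n-s}$ on $\mathcal F^\alpha$, and $W_n$ lowers the level by $n$. Define
$$Y_a(x)W=\exp\Big(\sum_{n\geq1}a\cdot\varphi_nx^n\Big)\,W\Big(\big(\varphi_n+\tfrac a{2n}x^{-n}\big)_{n\geq1}\Big),\qquad S_i=\operatorname{Res}_{x=0}Y_{a_i}(x),\qquad\mathcal W=\bigcap_i\ker S_i .$$

We use the following standard facts; see [FF], [FBZ, Ch. 15], [Ar], and [ACL] for the dependence on the level. The vertex algebra $\mathcal W$ contains the Miura image of the principal W-algebra of $\mathfrak g$ at level $-h^\vee-2/\gamma^2$, and equals it for generic $\gamma$. That algebra has generators $W^{(j)}\in\mathcal F_{s_j}$, $1\leq j\leq r$, with real coefficients and the following properties.

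**(W1)** $W^{(j)}=I_j(\varphi_1)+{}$monomials of lower degree, where $I_1,\dots,I_r$ are basic invariants of the Weyl group.

**(W2)** The eigenvalues of $W^{(1)}_0,\dots,W^{(r)}_0$ on $1\in\mathcal F^{Q+\lambda}$ generate the algebra of Weyl-invariant polynomials in $\lambda$.

The first generator is the Virasoro vector $2Q\cdot\varphi_2-\varphi_1\cdot\varphi_1$. Its zero mode $L_0$ equals $\Delta_\alpha+l$ on level $l$.

For an $r$-tuple $\nu$ of Young diagrams, let $W_{-\nu}$ be the product, in a fixed order, of the $W^{(j)}_{-n}$ with $n$ running over the row lengths of the $j$-th diagram. Put $\mathcal Q_{p,\nu}=W_{-\nu}1\in\mathcal F^{Q+ip}$ and $F_p(\nu,\nu')=\langle\mathcal Q_{p,\nu},\mathcal Q_{p,\nu'}\rangle$.

**Lemma 2.1.** *For almost every $p\in\mathfrak a$, the $\mathcal Q_{p,\nu}$ form a basis of $\mathcal F$, and only constants are annihilated by all the $W^{(j)}_n$ with $n>0$. In particular $\mathcal F^{Q+ip}$ is irreducible.*

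*Proof.* Choose $p$ at which the gradients $\nabla I_j(p)$ are independent, and let $\alpha=Q+itp$ with $t\to\infty$. A monomial of degree $d$ contributes $O(t^{d-1})$ to a nonzero mode. Hence for $n>0$, up to nonzero constants,
$$t^{1-s_j}W^{(j)}_{-n}\to\nabla I_j(p)\cdot\varphi_n,\qquad t^{1-s_j}W^{(j)}_{n}\to\nabla I_j(p)\cdot\partial_{\varphi_n}.$$
Both assertions hold for the limiting operators. At a given level, each says that a matrix with polynomial entries in $p$ has full rank. They therefore hold almost everywhere. Finally, a lowest vector of a nonzero submodule must be a constant, and constants generate $\mathcal F$. ∎

## 3. The Hamiltonian and the local fields

### 3.1. The semigroup of annuli

Put $T_tu=\mathcal A(u,e^{-t}\mathbb D)$. Let $T^0_t$ be the same operator with all $\mu_i=0$. For $D=e^{-t}\mathbb D$ we have $c_D=c+B_t-Qt$ and $\varphi_D=\varphi(t)$. Here $B$ is a standard Brownian motion and $\varphi(t)$ is an independent stationary Ornstein–Uhlenbeck process with generator $-\mathbf P$. By Girsanov's theorem $T_t^0=e^{-t\mathbf H^0}$, where
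$$\mathbf H^0=-\tfrac12\Delta_c+\tfrac12|Q|^2+\mathbf P .$$

Let $\varphi^{(k)}(\theta)=\sum_{0<|n|\leq k}\varphi_ne^{in\theta}$, and set
$$\mathsf V_{i,k}=\int_0^{2\pi}:\!e^{a_i\cdot\varphi^{(k)}(\theta)}\!:d\theta,\qquad\mathsf V_k=\sum_i\mu_ie^{a_i\cdot c}\,\mathsf V_{i,k}.$$
Let $\mathbf H_k=\mathbf H^0+\mathsf V_k$ be the form sum, with form $q_k$. As $k\to\infty$, the martingale $\int_0^t\mathsf V_k(c+B_s-Qs,\varphi(s))\,ds$ converges to $M(\mathbb D\setminus e^{-t}\mathbb D)$. The Feynman–Kac formula and dominated convergence give $e^{-t\mathbf H_k}\to T_t$ strongly, and also $T_t\to1$ strongly as $t\to0$.

Thus $T_t=e^{-t\mathbf H}$ for a self-adjoint operator $\mathbf H$, the **Toda Hamiltonian**, and $\mathbf H_k\to\mathbf H$ in the strong resolvent sense. This is the construction of [GKRV1]. We shall never need the domain of $\mathbf H$.

### 3.2. Estimates on amplitudes

For a state $u$, let $|u|_q(c)=\|u(c,\cdot)\|_{L^q(\mathbb P_{\mathbb T})}$. A *weight* is a function $w>0$ on $\mathfrak a$ such that $\log w$ is Lipschitz. We write $u=O(w)$ if $\sup_c|u|_q/w<\infty$ for every $q<\infty$, and we speak of convergence in $O(w)$ for these norms.

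For an operator $B$, the notation $B\prec w$ means
$$|Bu|_2(c)^2\leq Cw(c)^2\int e^{-|c-c'|^2/C}\,|u|_2(c')^2\,dc' .$$
In that case, for any weight $w'$, the operator $B$ is bounded from $w'\mathcal H$ to $ww'\mathcal H$, and $|u|_2\leq w'$ implies $|Bu|_2\leq Cww'$. The constants depend on $w'$ only through the Lipschitz constant of $\log w'$. In particular $\|Bu\|\leq C\|wu\|$.

**Lemma 3.1.**

*(i) If $u_j=O(e^{-Q\cdot c}w_j)$, then the amplitude (2.1) is $O(e^{-Q\cdot c}\eta^b\prod_jw_j)$ for every $b\geq0$. It depends continuously on the $u_j$, locally uniformly in the discs.*

*(ii) Let $t$ lie in a compact subset of $[1,\infty)$, and let $Z$ be a functional of $\phi$ with $\|Z\|_{L^4(\mathbb P)}\leq w(c)$. Then the operator $u\mapsto e^{-Q\cdot c}\,\mathbb E_\varphi\big[Z\,u[e^{-t}\mathbb D]\big]$ is $\prec w$. In particular*
$$T^0_t\prec1,\qquad T_t\prec\eta,\qquad T_t-T_t^0\prec\vartheta^{1/4}.\tag{3.1}$$

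*(iii) For $t>0$ and $q\leq1+e^{2t}$ one has $|T_tu|_q\leq e^{-t|Q|^2/2}e^{t\Delta_c/2}|u|_2$. If $u$ has spin $s$, then*
$$|T_tu|_2\leq e^{-t(|Q|^2/2+|s|)}\,e^{t\Delta_c/2}|u|_2 .\tag{3.2}$$

*Proof.* (i) Since $c_D$ is Gaussian and independent of $\varphi_D$,
$$|u|_q\leq e^{-Q\cdot c}w\quad\Longrightarrow\quad\|u[D]\|_{L^q(\mathbb P)}\leq Cw(c).\tag{3.3}$$
The negative moments of the chaos give $\|e^{-M(B)}\|_{L^q}\leq C\eta^b$ for any disc $B$. Now apply the inequalities of Jensen and Hölder.

(ii) Nelson's hypercontractivity [Nel] gives $\|f(\varphi(0))\,g(\varphi(t))\|_{L^{4/3}}\leq\|f\|_2\|g\|_2$ when $e^{-t}\leq\frac12$. Pair the state with $f\in\mathfrak F$ and separate $Z$ by Hölder's inequality. Then apply Nelson's bound conditionally on $B_t$, and integrate over the Gaussian law of $B_t$. For the last bound in (3.1), note that
$$\mathbb E\big[(1-e^{-M(\mathbb D)})^4\big]\leq\mathbb E\min(1,M(\mathbb D))\leq C\vartheta .$$

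(iii) The first bound follows from $|T_tu|\leq T^0_t|u|$ and hypercontractivity. The bound (3.2) holds for $T_t^0$ because $\mathbf P\geq|s|$. Multiplication by $e^{-t\mathsf V_k}$ preserves the spin and decreases $|u|_2$ at every $c$. Trotter's formula gives (3.2) for $e^{-t\mathbf H_k}$, and we let $k\to\infty$. States of exponential growth are handled by truncation in $c$. ∎

### 3.3. Chiral local fields

**Proposition 3.2.** *Let $\lambda\in\mathcal C$ and $s\in\mathbb Z$. Suppose that a state $u$ and a vector $f\in\mathfrak F$ have spin $s$, and that for some $\delta>0$*
$$|u-e^{\lambda\cdot c}f|_2\leq Ce^{\lambda\cdot c}\vartheta^\delta.\tag{3.4}$$
*Let $v$ be the projection of $f$ on $\ker(\mathbf P-|s|)$, and put $\hat T_t=e^{t(E_\lambda+|s|)}T_t$.*

*Then $\hat T_nu$ converges in $O(e^{\lambda\cdot c})$, as the integer $n$ tends to infinity, to a state $\Psi_{\lambda,v}$ which depends only on $\lambda$ and, linearly, on $v$. This state is fixed by every $\hat T_t$. For each $q<\infty$ there is $\delta'>0$ such that $|\Psi_{\lambda,v}-e^{\lambda\cdot c}v|_q\leq Ce^{\lambda\cdot c}\vartheta^{\delta'}$.*

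*Proof.* Since $\lambda\cdot a_i<0$, we may decrease $\delta$ so that $\delta\leq\frac14$ and $|\lambda+\delta a_i|<|\lambda|$ for all $i$. Let $w=\sum_ie^{(\lambda+\delta a_i)\cdot c}$. By (3.2), $\hat T_1$ is a strict contraction on the space of spin $s$ states with the norm $\sup|\cdot|_2/w$.

Define $\hat T^0_t$ in the same way as $\hat T_t$. Then $\hat T_n^0(e^{\lambda\cdot c}f)=e^{\lambda\cdot c}f_n$, where $f_n\to v$ in $\mathfrak F$. The remainders $r_n=\hat T_nu-e^{\lambda\cdot c}f_n$ satisfy
$$r_{n+1}=\hat T_1r_n+(\hat T_1-\hat T_1^0)(e^{\lambda\cdot c}f_n).$$
By (3.1), the last term converges in the above norm. Hence $r_n$ converges in that norm to
$$r=\sum_{k\geq0}\hat T_k(\hat T_1-\hat T_1^0)(e^{\lambda\cdot c}v).$$
Set $\Psi_{\lambda,v}=e^{\lambda\cdot c}v+r$. This state is fixed by $\hat T_1$.

One more application of $\hat T_1\prec\eta$ gives convergence for the norm $\sup e^{-\lambda\cdot c}|\cdot|_2$. Lemma 3.1(iii) upgrades this to every $q$. In particular $|r|_2\leq C\min(e^{\lambda\cdot c},w)\leq Ce^{\lambda\cdot c}\vartheta^\delta$, and the bound on $|r|_q$ follows by interpolation.

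Finally let $t\in[1,2]$. By (3.1), $\hat T_t\Psi_{\lambda,v}$ satisfies (3.4) with $f=v$. It is fixed by $\hat T_1$, so it equals $\Psi_{\lambda,v}$. This implies invariance for all $t$. ∎

Let $\alpha=Q+\lambda$ and $v\in\mathcal F_l$. We define the **local field** $V_{\alpha,v}(z)$, inside an amplitude, as the insertion of $\rho^{-E_\lambda-l}\Psi_{\lambda,v}$ in $B(z,\rho)$. By the gluing rule, the amplitude does not depend on the small radius $\rho$.

For $v=1$, take $u=e^{\lambda\cdot c}$ in the proposition. This shows that $V_{\alpha,1}(z)$ is the usual vertex operator $V_\alpha(z)=\lim\epsilon^{|\alpha|^2/2}e^{\alpha\cdot\phi_\epsilon(z)}$. By Girsanov's theorem,
$$\Psi_\lambda:=\Psi_{\lambda,1}=\lim_{t\to\infty}e^{tE_\lambda}T_te^{\lambda\cdot c}=e^{\lambda\cdot c}\,\mathbb E_\varphi\Big[\exp\Big(-\sum_i\mu_i\int_{\mathbb D}|x|^{-a_i\cdot\alpha}M_i(d^2x)\Big)\Big].\tag{3.5}$$
Since $-Q\in\mathcal C$, the weight $\alpha=0$ is allowed. The **current** of $W\in\mathcal F$ is $W(z)=V_{0,W}(z)$.

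## 4. Ward identities

### 4.1. Holomorphy of the currents

**Proposition 4.1.** *If $W\in\mathcal W$, every amplitude containing $W(z)$ is holomorphic in $z$ away from the other insertions.*

*Proof.* We may assume $W\in\mathcal F_s$ with $s\geq1$. By the gluing rule and Lemma 3.1, it is enough to treat the amplitude $\Xi(z)=\mathcal A(W(z))$ with no other insertion. It is locally bounded in $O(e^{-Q\cdot c})$. So it suffices to prove holomorphy for fixed $c$, after pairing with a bounded function of $\varphi$. Derivatives below are understood in this sense.

**Step 1: regularisation.** Let $W^{[\rho]}(z)=\rho^{-s}W(\varphi_{B(z,\rho)})$ be the free current. Suppose that $B(z,\rho)$ lies in a disc $D$, and let $h$ be the harmonic extension of $\phi|_{\partial D}$. Then
$$\mathbb E\big[W^{[\rho]}(z)\,\big|\,\phi\text{ outside }D\big]=W\big((\partial^nh(z)/n!)_{n\geq1}\big).\tag{4.1}$$
Indeed, $\rho^{-n}\varphi_{B(z,\rho),n}$ is the sum of $\partial^nh(z)/n!$ and a coefficient $\zeta_n$ of the Dirichlet field in $D$. After rescaling, that field has covariance $\log|1-x\bar y|-\log|x-y|$. On the circle $\partial B(z,\rho)$, this kernel has no Fourier mode $(n,n')$ with $n,n'\geq1$. Hence all contractions between the $\zeta_n$ vanish, which proves (4.1).

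Fix a smooth radial function $\chi:\mathbb C\to[0,1]$ with $\chi=0$ for $|x|\leq\frac12$ and $\chi=1$ for $|x|\geq\frac34$. Put
$$u=e^{-Q\cdot c}\,\mathbb E_\varphi\big[W^{[1/4]}(0)\,e^{-M(\chi)}\big].$$
By (4.1) and Hölder's inequality, $u$ satisfies (3.4) with $\lambda=-Q$ and $f=W$. Fix a small $\rho$, and let $\epsilon=e^{-n}\rho$ and $\chi_z=\chi((\cdot-z)/\epsilon)$. The gluing rule gives
$$\Xi_n(z):=e^{-Q\cdot c}\,\mathbb E_\varphi\big[W^{[\epsilon/4]}(z)\,e^{-M(\chi_z)}\big]=\rho^{-s}\mathcal A\big(e^{ns}T_nu,B(z,\rho)\big).$$
By Proposition 3.2, $\Xi_n\to\Xi$ locally uniformly.

**Step 2: differentiation.** For $z$ near $z_0$, the disc $D=B(z_0,\epsilon/3)$ contains $B(z,\epsilon/4)$, and $\chi_z$ vanishes on $D$. We may therefore replace $W^{[\epsilon/4]}(z)$ by the right-hand side of (4.1), which is holomorphic in $z$. Since $M(\mathbb D)$ has a moment of order greater than $1$, we can differentiate under the expectation. So $\Xi_n$ is $C^1$, and only $\chi_z$ contributes to $\partial_{\bar z}$. Gluing again, we find
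$$\partial_{\bar z}\Xi_n(z)=\rho^{-s-1}\sum_i\mathcal A\big(e^{n(s+1)}T_n\xi_i,B(z,\rho)\big),$$
where
$$\xi_i=\mu_ie^{-Q\cdot c}\,\mathbb E_\varphi\big[W^{[1/4]}(0)\,M_i(\bar\partial\chi)\,e^{-M(\chi)}\big].$$

**Step 3: the limit.** The state $\xi_i$ has spin $s-1$. Choose $1<q<4/|a_i|^2$, and let $h$ be the harmonic extension of $\varphi$. Then
$$\mathbb E_\varphi\big[M_i(|\bar\partial\chi|)^q\big]^{1/q}\leq Ce^{a_i\cdot c}\exp\Big(2\sup_{|x|\leq3/4}|h(x)|\Big),$$
and the last factor has moments of all orders. Hölder's inequality shows that $\xi_i$ satisfies (3.4) with $\lambda=a_i-Q\in\mathcal C$ and
$$f=f_i=\mu_ie^{-a_i\cdot c}\,\mathbb E_\varphi\big[W^{[1/4]}(0)\,M_i(\bar\partial\chi)\big].$$

We compute the projection of $f_i$ on $\mathcal F_{s-1}$. Under the Girsanov shift by $a_i\cdot X(x)$, the variable $4^n\varphi_{B(0,1/4),n}$ moves by $a_ix^{-n}/2n$, and $\overline{\varphi_n}$ moves by $a_ix^n/2n$. The covariance between these two variables is $\frac1{2n}\mathrm{Id}$. Hence, for $v\in\mathcal F_{s-1}$,
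$$\langle v,f_i\rangle=\mu_i\int\bar\partial\chi(x)\,\langle v,Y_{a_i}(x)W\rangle\,d^2x=\mu_i\langle v,S_iW\rangle\int\frac{\bar\partial\chi(x)}x\,d^2x=\pi\mu_i\langle v,S_iW\rangle .$$
Since $E_{a_i-Q}+(s-1)=s+1$, Proposition 3.2 gives $e^{n(s+1)}T_n\xi_i\to\pi\mu_i\Psi_{a_i-Q,S_iW}$. We have thus proved, for any $W\in\mathcal F_s$, the equation of motion
$$\partial_{\bar z}W(z)=\pi\sum_i\mu_i\,V_{a_i,S_iW}(z).$$
For $W\in\mathcal W$ the right-hand side vanishes. ∎

For $W=\varphi_1$, the last identity is the Toda equation $\partial\bar\partial\phi=\frac\pi2\sum_i\mu_ia_iV_{a_i}$.

### 4.2. Modes

Let $W\in\mathcal W\cap\mathcal F_s$ have real coefficients; such vectors span $\mathcal W$. For any radius $\rho_0\in(e^{-1},1)$ set
$$K_nu=\oint_{|z|=\rho_0}z^{n+s-1}\,\mathcal A\big(W(z);u,e^{-1}\mathbb D\big)\,\frac{dz}{2\pi i},\qquad\widetilde K_nu=\overline{K_n\bar u}.$$
Define $K_n^0$ and $\widetilde K^0_n$ likewise, with the free current and with $\mu_i=0$. By Wick's theorem (compare [Ce3]), for $v\in\mathcal F_l$ and $\tilde v\in\widetilde{\mathcal F}_{\tilde l}$,
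$$K_n^0\big(e^{\lambda\cdot c}\,v\otimes\tilde v\big)=e^{-E_\lambda-l-\tilde l}\,e^{\lambda\cdot c}\,(W_nv)\otimes\tilde v,\tag{4.2}$$
where $W_n$ acts in $\mathcal F^{Q+\lambda}$. The operator $\widetilde K^0_n$ acts in the same way on the second factor.

We put $\mathbf W_n=K_ne^{\mathbf H}$ on states of bounded energy. On a state with $T_tu=e^{-tE}u$ for all $t$, we put $\mathbf W_nu=e^EK_nu$. The same definitions give $\widetilde{\mathbf W}_n$.

**Proposition 4.2 (Ward identities).** *There is $\delta>0$ such that*
$$K_n^0\prec1,\qquad K_n-K_n^0\prec\vartheta^\delta,\qquad K_nT_t=e^{-nt}\,T_tK_n,\tag{4.3}$$
*and the same holds for $\widetilde K_n$. For $\alpha\in Q+\mathcal C$ and $v\in\mathcal F^\alpha$, one has inside amplitudes the Laurent expansion*
$$W(y)V_{\alpha,v}(z)=\sum_n(y-z)^{-n-s}\,V_{\alpha,W_nv}(z).\tag{4.4}$$

*Proof.* The first two bounds follow from Lemma 3.1(ii). Indeed, (3.3) and Proposition 3.2 give
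$$\big\|\rho^{-s}\Psi_{-Q,W}[B(z,\rho)]-W^{[\rho]}(z)\big\|_{L^4}\leq C\vartheta^\delta,$$
and $W^{[\rho]}(z)(1-e^{-M(\mathbb D)})$ obeys the same bound by Hölder's inequality.

Next, integrate $z^{n+s-1}\mathcal A(W(z);u,e^{-1-t}\mathbb D)$ over a circle. By gluing, a radius in $(e^{-1},1)$ gives $K_nT_tu$, while a radius in $(e^{-1-t},e^{-t})$ gives $e^{-nt}T_tK_nu$. The two integrals agree by Proposition 4.1.

For (4.4), it suffices by gluing to show that $u=\mathbf W_n\Psi_{\lambda,v}$ equals $\Psi_{\lambda,W_nv}$ when $v\in\mathcal F_l$. By rotation covariance, $u$ has spin $l-n$. By (4.2) and (4.3), it satisfies (3.4) with $f=W_nv$, and $T_tu=e^{-t(E_\lambda+l-n)}u$. If $n\leq l$, Proposition 3.2 gives the claim. If $n>l$, it says that $e^{2k(n-l)}u$ converges as $k\to\infty$, so $u=0$. ∎

## 5. Spectral resolution of the Hamiltonian

We shall use non-stationary phase in the following form. Let $h\in C_c^\infty(\mathfrak a)$, and let the real phase $\Theta$ range over a bounded subset of $C^\infty$. For $\tau\geq1$ consider the packet
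$$f(c)=\int h(p)\,e^{i(p\cdot c-\tau\Theta(p))}\,dp .$$
It is $O((\tau+|c|)^{-\infty})$ when $c/\tau$ stays away from $\nabla\Theta(\operatorname{supp}h)$. If the latter set stays in a compact subset of $\mathcal C$, it follows that $\|\vartheta^\delta f\|=O(\tau^{-\infty})$ for every $\delta>0$.

### 5.1. Wave operators

Let $\mathcal H_\pm\subset\mathcal H$ consist of the states whose Fourier transform in $c$ vanishes outside $\pm\mathcal C$. Let $\mathcal D_\pm$ be the dense subspace on which this transform lies in $C_c^\infty(\pm\mathcal C)\otimes\mathcal F\otimes\widetilde{\mathcal F}$.

**Proposition 5.1.** *The strong limits $\Omega_\pm=\lim_{t\to\pm\infty}e^{it\mathbf H}e^{-it\mathbf H^0}$ exist on $\mathcal H_\pm$. They are isometries, and*
$$T_t\Omega_\pm=\Omega_\pm T_t^0,\qquad K_n\Omega_\pm=\Omega_\pm K_n^0,\qquad\widetilde K_n\Omega_\pm=\Omega_\pm\widetilde K_n^0 .$$

*Proof.* We use Cook's method. Fix $\varrho\in C_c^\infty((1,2))$ with integral $1$. For $f\in\mathcal D_\pm$ put
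$$\mathcal Jf=\int\varrho(s)\,T_se^{s\mathbf H^0}f\,ds,\qquad\mathcal Ef=\int\varrho'(s)\,(T_s-T_s^0)\,e^{s\mathbf H^0}f\,ds .$$
Integration by parts gives $\mathbf H\mathcal J-\mathcal J\mathbf H^0=\mathcal E$. Let $f_t=e^{-it\mathbf H^0}f$. By (3.1) and non-stationary phase, $\mathcal Ef_t$ and $(\mathcal J-1)f_t$ are $O(|t|^{-\infty})$ as $t\to\pm\infty$. Hence the limits exist, and
$$\Omega_\pm f=\mathcal Jf+i\int_0^{\pm\infty}e^{it\mathbf H}\mathcal Ef_t\,dt.\tag{5.1}$$
For later use we record the resulting bound
$$\|\Omega_\pm f-f\|\leq C\sup_{1\leq s\leq2}\Big(\|\vartheta^{1/4}e^{s\mathbf H^0}f\|+\int_0^\infty\|\vartheta^{1/4}e^{s\mathbf H^0}f_{\pm t}\|\,dt\Big).\tag{5.2}$$

The isometry property and the first intertwining relation hold for all wave operators. By (4.3), $K_ne^{it\mathbf H}=e^{it(\mathbf H+n)}K_n$, and the same is true in the free theory. Therefore
$$K_ne^{it\mathbf H}f_t-e^{it\mathbf H}e^{-it\mathbf H^0}K^0_nf=e^{it(\mathbf H+n)}(K_n-K_n^0)f_t .$$
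The right-hand side has norm at most $C\|\vartheta^\delta f_t\|$, which tends to $0$. The proof for $\widetilde K_n$ is identical. ∎

### 5.2. Asymptotic completeness

Put $\chi_i=\min(1,e^{a_i\cdot c/2})$. The next lemma says that a state of bounded energy spends a finite total time near the walls or beyond them.

**Lemma 5.2.** *For every $E$ there is $C_E$, independent of $k$, such that if $u=1_{[0,E]}(\mathbf H_k)u$ and $u_t=e^{-it\mathbf H_k}u$, then*
$$\int_{\mathbb R}\Big(\|\mathsf V_k^{1/2}u_t\|^2+\sum_i\|\chi_iu_t\|^2\Big)dt\leq C_E\|u\|^2 .$$

*Proof.* **Step 1: repulsion.** Define $\varpi\in\mathfrak a$ by $a_i\cdot\varpi=1$ for all $i$, and let $(\mathsf t_yu)(c)=u(c+y\varpi)$. These translations commute with $\mathbf H^0$ and satisfy $\mathsf t_y\mathsf V_k=e^y\mathsf V_k\mathsf t_y$. They preserve the form domain, and
$$\frac d{dt}\langle u_t,\mathsf t_yu_t\rangle=i\,q_k(u_t,\mathsf t_yu_t)-i\,q_k(\mathsf t_{-y}u_t,u_t)=-2i\sinh(y/2)\,\big\langle\mathsf V_k^{1/2}u_t,\mathsf t_y\mathsf V_k^{1/2}u_t\big\rangle .$$
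Integrate over a finite time interval, divide by $y$ and let $y\to0$. Since $\|\nabla u_t\|^2\leq2E\|u\|^2$, we obtain
$$\int_{\mathbb R}\|\mathsf V_k^{1/2}u_t\|^2dt\leq2|\varpi|\sqrt{2E}\,\|u\|^2 .$$

**Step 2: coercivity.** We claim that there is $\Lambda$ such that $\mathbf P+\Lambda\mathsf V_{i,k}\geq E+3$ on $\mathfrak F$ for all $i$ and $k$.

Let $Z_k=\int_0^1\mathsf V_{i,k}(\varphi(s))\,ds$. This martingale converges in $L^1$ to a variable $Z>0$. The Feynman–Kac formula, the argument of Lemma 3.1(ii) and Jensen's inequality give
$$\big\|e^{-\mathbf P-\Lambda\mathsf V_{i,k}}\big\|\leq\|e^{-\Lambda Z_k}\|_{L^4}\leq\|e^{-\Lambda Z}\|_{L^4}.$$
The right-hand side tends to $0$ as $\Lambda\to\infty$, which proves the claim.

**Step 3: the mass near a wall.** We have $|\nabla\chi_i|\leq\chi_i$ and $\chi_i^2\leq e^{a_i\cdot c}$. We also have the localisation identity
$$q_k(\chi_iu_t,\chi_iu_t)=\operatorname{Re}\langle\chi_iu_t,\chi_i\mathbf H_ku_t\rangle+\tfrac12\|u_t\nabla\chi_i\|^2 .$$
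Applying Step 2 to $\chi_iu_t$ therefore gives
$$(E+2)\|\chi_iu_t\|^2\leq\operatorname{Re}\langle\chi_iu_t,i\partial_t\chi_iu_t\rangle+\Lambda\mu_i^{-1}\|\mathsf V_k^{1/2}u_t\|^2 .$$

Let $\zeta$ be a real Schwartz function with $\zeta(0)=1$ and Fourier support in $[-1,1]$. For $\tau\geq1$ put $g(t)=\zeta(t/\tau)\chi_iu_t$. Multiply the last inequality by $\zeta(t/\tau)^2$ and integrate. As $\zeta$ is real, the first term on the right becomes $\int\operatorname{Re}\langle g,i\partial_tg\rangle\,dt$.

The time frequencies of $g$ have modulus at most $E+1$. By Plancherel's theorem, this term is at most $(E+1)\int\|g\|^2dt$. Hence $\int\|g\|^2dt\leq C\int\|\mathsf V_k^{1/2}u_t\|^2dt$. Let $\tau\to\infty$, and use Fatou's lemma and Step 1. ∎

**Proposition 5.3 (Completeness).** *The operators $\Omega_\pm:\mathcal H_\pm\to\mathcal H$ are unitary.*

*Proof.* Complex conjugation exchanges the two signs, so we treat $\Omega_+$. The orthogonal complement of its range reduces $\mathbf H$. It is therefore enough to show that a vector $u$ of bounded energy in this complement vanishes.

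Let $u_t=e^{-it\mathbf H}u$. Choose a continuous compactly supported $\psi$ with $\psi(\mathbf H)u=u$. Then $u^k_t=e^{-it\mathbf H_k}\psi(\mathbf H_k)u$ converges to $u_t$. By Lemma 5.2, the measures
$$\Big(\|\mathsf V_k^{1/2}u^k_t\|^2+\sum_i\|\chi_iu^k_t\|^2\Big)dt$$
converge vaguely, along a subsequence, to a finite measure $\mathfrak m$ on $\mathbb R$.

Fix a smooth $j:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\mathsf J=\prod_ij(a_i\cdot c)$. Since $1-\mathsf J\leq C\sum_i\chi_i$, Fatou's lemma gives
$$\int\|(1-\mathsf J)u_t\|^2dt<\infty.\tag{5.3}$$
We shall prove that $\|\mathsf Ju_t\|\to0$ as $t\to+\infty$. Together with (5.3) and $\|u_t\|=\|u\|$, this gives $u=0$.

**Step 1: odd free waves.** Let $\Pi$ be the projection on the states that are odd in $c$ under every reflection of the Weyl group. Put $\Pi_n=\Pi\,1_{[0,n]}(\mathbf H^0)$. Take $f=\Pi_nf$ and $f_t=e^{-it\mathbf H^0}f$.

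Fix $i$, and view $f_t$ as an odd function of $x=a_i\cdot c/|a_i|$ with values in $L^2(a_i^\perp;\mathfrak F)$. The evolution of the other variables is unitary. Hence $\|f_t(x)\|$ is the norm of $\int_0^\infty\sin(\xi x)e^{-it\xi^2/2}g(\xi)\,d\xi$, where $g$ is the sine transform of $f$. Plancherel's theorem in $t$ and the bound $\sin^2(\xi x)/\xi\leq|x|$ give the first of the estimates
$$\int\|f_t(x)\|^2dt\leq C|x|\,\|f\|^2,\qquad\int\|\partial_xf_t(x)\|^2dt\leq C_n\|f\|^2.\tag{5.4}$$
The second follows in the same way, because $\xi^2\leq2n$ on the support of $g$.

**Step 2: strong convergence.** We have
$$\frac d{dt}\langle\mathsf Jf_t,u_t^k\rangle=i\big\langle(\nabla\mathsf J\cdot\nabla+\tfrac12\Delta_c\mathsf J)f_t,u^k_t\big\rangle-i\big\langle\mathsf V_k^{1/2}\mathsf Jf_t,\mathsf V_k^{1/2}u_t^k\big\rangle .$$
Let $1_i$ be the indicator of the slab $-2\leq a_i\cdot c\leq-1$. The first term is at most
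$$C\sum_i\big(\|1_if_t\|+\|1_i\,a_i\cdot\nabla f_t\|\big)\,\|\chi_iu_t^k\| .$$
On the finite-dimensional space $\{\mathbf P\leq n\}$, the form of $\mathsf V_{i,k}$ does not depend on $k\geq n$. Therefore
$$\|\mathsf V_k^{1/2}\mathsf Jf_t\|^2\leq C_n\sum_i\|1_{\{a_i\cdot c\leq0\}}e^{a_i\cdot c/2}f_t\|^2 .$$
Integrate in $t$, apply Cauchy–Schwarz and (5.4), and let $k\to\infty$. We get
$$\big|\langle\mathsf Jf_{t_2},u_{t_2}\rangle-\langle\mathsf Jf_{t_1},u_{t_1}\rangle\big|\leq C_n\|f\|\;\mathfrak m([t_1,t_2])^{1/2}.$$
Thus $\Pi_ne^{it\mathbf H^0}\mathsf Ju_t$ converges in norm as $t\to+\infty$.

**Step 3: the limit is zero.** The states $f=\sum_\sigma\det(\sigma)\,f^+(\sigma\,\cdot)$, with $f^+\in\mathcal D_+$, are dense in the range of $\Pi$. For such a state, non-stationary phase gives $\mathsf Jf_t-f^+_t\to0$. Hence $\langle\mathsf Jf_t,u_t\rangle\to\langle\Omega_+f^+,u\rangle=0$. So $\Pi e^{it\mathbf H^0}\mathsf Ju_t\to0$ weakly, and Step 2 gives $\|\Pi_n\mathsf Ju_t\|\to0$ for every $n$.

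The energy bound on $u_t^k$ shows that $(\mathbf H^0)^{1/2}\mathsf Ju_t$ is bounded uniformly in $t$. Hence $\|(\Pi-\Pi_n)\mathsf Ju_t\|\leq Cn^{-1/2}$, and so $\|\Pi\mathsf Ju_t\|\to0$. Finally, $\mathsf Ju_t$ is supported in one chamber. Its squared norm is therefore $\|\Pi\mathsf Ju_t\|^2$ times the order of the Weyl group. ∎

### 5.3. From disc amplitudes to scattering states

For $x\in\mathcal C$ let $b(x)=\max_i\min_{0\leq t\leq1/4}|x+ta_i|$. Then
$$b(x)<|x|,\qquad e^{x\cdot c}\,\vartheta(c)^{1/4}\leq e^{b(x)|c|}.\tag{5.5}$$
Consider the open set
$$\mathcal U=\big\{\lambda:\ \operatorname{Re}\lambda\in\mathcal C,\ \operatorname{Re}\sqrt{\lambda\cdot\lambda}>b(\operatorname{Re}\lambda)\big\},$$
where the square root has nonnegative real part. It contains every $zp$ with $p\in\mathcal C$ and $\operatorname{Re}z>0$. We keep only the connected component containing these points.

**Proposition 5.4.** *The family (3.5) extends holomorphically to $\mathcal U$, with values in $e^{\beta|c|}\mathcal H$ for $\beta>|\operatorname{Re}\lambda|$. Let $h\in C_c^\infty(\mathcal C)$ and $\beta>0$. As $z\to\pm i$ with $|z|=1$ and $\operatorname{Re}z>0$,*
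$$\int h(p)\,\Psi_{zp}\,dp\longrightarrow\Omega_\pm\int h(p)\,e^{\pm ip\cdot c}\,dp\qquad\text{in }e^{\beta|c|}\mathcal H .$$

*Proof.* **Step 1: a weighted bound in complex time.** We use the method of Davies [Da]. Let $\mathbf L=\mathbf H-\frac12|Q|^2$, and let $|z|=1$ with $\operatorname{Re}z>0$. Let $w_t(c)$ be Lipschitz, bounded below for bounded $t$, and such that $\partial_tw\leq-|\nabla w|^2/(2\operatorname{Re}z)$. We claim that
$$\|e^{-w_0}e^{-t\bar z\mathbf L}u\|\leq\|e^{-w_t}u\|.\tag{5.6}$$
It suffices to prove this with $\mathbf L_k=\mathbf H_k-\frac12|Q|^2$ in place of $\mathbf L$. Put $v=e^{-w_{t-s}}e^{-s\bar z\mathbf L_k}u$. Dropping the nonnegative terms coming from $\mathbf P$ and $\mathsf V_k$, we find
$$\tfrac12\partial_s\|v\|^2\leq\langle v,(\partial_tw)v\rangle+\tfrac12\operatorname{Re}z\,\big(\|v\nabla w\|^2-\|\nabla v\|^2\big)+|\operatorname{Im}z|\,\|\nabla v\|\,\|v\nabla w\| .$$
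The sum of the last two terms is at most $\|v\nabla w\|^2/(2\operatorname{Re}z)$. This proves (5.6).

Take $w_t=\beta|c|-t\beta^2/(2\operatorname{Re}z)$, and let $\zeta=|\zeta|z$ satisfy $\operatorname{Re}\zeta>\beta$. By (5.6), the resolvent
$$\big(\mathbf L+\tfrac12\zeta^2\big)^{-1}=\bar z\int_0^\infty e^{-t\bar z\mathbf L}\,e^{-tz|\zeta|^2/2}\,dt\tag{5.7}$$
extends to $e^{\beta|c|}\mathcal H$, with norm at most $2/((\operatorname{Re}\zeta)^2-\beta^2)$. By density it is holomorphic in $\zeta$ on that space.

**Step 2: continuation.** Define $\mathcal J$ and $\mathcal E$ on exponentials by means of $e^{s\mathbf H^0}e^{\lambda\cdot c}=e^{sE_\lambda}e^{\lambda\cdot c}$. By (3.1) and (5.5), $\mathcal Ee^{\lambda\cdot c}$ lies in $e^{\beta|c|}\mathcal H$ for every $\beta>b(\operatorname{Re}\lambda)$. Hence
$$\Psi_\lambda=\mathcal Je^{\lambda\cdot c}-\big(\mathbf L+\tfrac12\lambda\cdot\lambda\big)^{-1}\mathcal Ee^{\lambda\cdot c}\tag{5.8}$$
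is holomorphic on $\mathcal U$. For real $\lambda$, the $t$-derivative of $e^{tE_\lambda}T_t\mathcal Je^{\lambda\cdot c}$ is $-e^{tE_\lambda}T_t\mathcal Ee^{\lambda\cdot c}$. Integrating over $t\geq0$ shows that (5.8) agrees with (3.5).

**Step 3: boundary values.** By (5.7) and (5.8),
$$\int h(p)\Psi_{zp}\,dp=\mathcal Jf^z_0-\bar z\int_0^\infty e^{-t\bar z\mathbf L}\mathcal Ef_t^z\,dt,\qquad f_t^z=\int h(p)\,e^{z(p\cdot c-t|p|^2/2)}\,dp.\tag{5.9}$$
For $z=\pm i$, the right-hand side is (5.1). It remains to justify the passage to the limit.

Suppose that $|p|\leq P$ on $\operatorname{supp}h$, and put
$$w_t(c)=\operatorname{Re}z\,\max_{|p|\leq P}\big(p\cdot c-\tfrac t2|p|^2\big).$$
This function is nonnegative, is $P$-Lipschitz in $c$, and solves $\partial_tw=-|\nabla w|^2/(2\operatorname{Re}z)$. Moreover the exponential in $f^z_t$ has modulus at most $e^{w_t}$.

Integration by parts in $p$ works uniformly in $z$. For $s\in[1,2]$, it shows that $e^{-w_t}e^{s\mathbf H^0}f_t^z$ is bounded, and is $O((1+t+|c|)^{-\infty})$ when $c/t$ stays away from $\operatorname{supp}h$. By (5.6) and (3.1),
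$$\|e^{-w_0}e^{-t\bar z\mathbf L}\mathcal Ef^z_t\|\leq C\sup_{1\leq s\leq2}\|\vartheta^{1/4}e^{-w_t}e^{s\mathbf H^0}f_t^z\|=O((1+t)^{-\infty}),$$
uniformly in $z$.

Now fix $t$ and let $z\to\pm i$. The functions $e^{-w_t}e^{s\mathbf H^0}f_t^z$ converge in $\mathcal H$. The operators $e^{-w_t}T_se^{w_t}$, $e^{-w_t}T^0_se^{w_t}$ and $e^{-w_0}e^{-t\bar z\mathbf L}e^{w_t}$ converge strongly, since they are uniformly bounded and converge on states with compact support in $c$. By dominated convergence, the right-hand side of (5.9), multiplied by $e^{-w_0}$, converges in $\mathcal H$ to its value at $z=\pm i$. As $w_0=P\operatorname{Re}z\,|c|$, the proposition follows. ∎

### 5.4. The scattering matrix

**Proposition 5.5 (Factorised scattering).** *For $h\in C_c^\infty(-\mathcal C)$,*
$$\Omega_-\int h(p)\,e^{ip\cdot c}\,dp=\Omega_+\int h(p)\,R_{\sigma_*}(ip)\,e^{i\sigma_*p\cdot c}\,dp.\tag{5.10}$$

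*Proof.* **Step 1: the scattering operator is diagonal.** The unitary operator $\mathbf S=\Omega_+^*\Omega_-$ intertwines $T_1^0$ and all the $K^0_n$ and $\widetilde K_n^0$. Call a state *primary* if it does not depend on $\varphi$. By (4.2) and Lemma 2.1, the primary states of $\mathcal H_\pm$ form the orthogonal complement of the ranges of all the $K^0_n,\widetilde K^0_n$ with $n<0$. So $\mathbf S$ maps primary states onto primary states.

On primary states, $T^0_1$ and the operators $K_0^0$ are multiplications by functions of $p$. By (W2), these functions are Weyl-invariant and separate the points of a chamber. After identifying $p$ with $\sigma_*p$, the operator $\mathbf S$ thus commutes with a maximal abelian algebra of multiplications, and is itself a multiplication. Hence (5.10) holds with some measurable function $\mathsf r(p)$ in place of $R_{\sigma_*}(ip)$. We have to compute $\mathsf r$.

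**Step 2: a single wall.** Let $\mathbf H^{(i)}$ be the Hamiltonian in which only $\mu_i$ is kept. It is the sum of a Liouville Hamiltonian with coupling $|a_i|$, in the direction $a_i$, and a free Hamiltonian on $a_i^\perp$. Its wave operators $\Omega^{(i)}_\pm$ are those of rank one, tensored with the identity. They satisfy (5.2) with $\min(1,e^{a_i\cdot c})$ in place of $\vartheta$.

By [BGKRV, Theorem 1.2], the rank one family (3.5) with coupling $a\in(0,2)$ is entire in $\lambda$, and
$$\Psi_\lambda=-\big(\pi\mu\,\ell(a^2/4)\big)^{-2\lambda/a}\,\frac{\Gamma(1+a\lambda/2)\,\Gamma(1+2\lambda/a)}{\Gamma(1-a\lambda/2)\,\Gamma(1-2\lambda/a)}\,\Psi_{-\lambda}.$$
In our notation this coefficient is $R_{s_i}$, where $s_i$ is the reflection in $a_i^\perp$. Proposition 5.4 in rank one now gives, for $h$ supported in $\{a_i\cdot p>0\}$,
$$\Omega^{(i)}_-\int h(p)\,e^{ip\cdot c}dp=\Omega_+^{(i)}\int h(p)\,R_{s_i}(ip)\,e^{is_ip\cdot c}dp.\tag{5.11}$$
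This settles the case $r=1$. From now on $r\geq2$.

**Step 3: locality.** We use the unitary group generated by the bounded operator $T=e^{-\mathbf H}$. Let $(T',w)$ be one of the pairs
$$\big(e^{-\mathbf H^0},\ \vartheta^{1/4}\big),\qquad\Big(e^{-\mathbf H^{(i)}},\ \min\big(1,\max_{j\neq i}e^{a_j\cdot c/4}\big)\Big).$$
Lemma 3.1(ii) gives $T-T'\prec w$, and $T'$ is bounded on $w^{-1}\mathcal H$. Duhamel's formula yields
$$\|(e^{itT}-e^{itT'})u\|\leq C_0\,e^{C_0|t|}\,\|wu\|.\tag{5.12}$$
Consider bounded states depending on $\tau\to\infty$ and supported in $\{w\leq e^{-d\tau}\}$, up to errors $o(1)$ in norm. By (5.12) and unitarity, the two evolutions of these states agree up to $o(1)$ for $|t|\leq d\tau/2C_0$.

**Step 4: a billiard trajectory.** Fix $p_0\in-\mathcal C$ and put $v(p)=e^{-E_{ip}}p$. Choose $y\in\mathfrak a$ so that the line $y+tv(p_0)$ crosses the root hyperplanes at distinct times $t_1<\dots<t_L$. Let $\sigma_l$ be the Weyl group element which maps the part of the line between $t_l$ and $t_{l+1}$ into $\mathcal C$. Then $\sigma_0=1$, $\sigma_L=\sigma_*$, and $\sigma_l=s_{i_l}\sigma_{l-1}$ for some simple reflection $s_{i_l}$. At time $t_l$ the folded line lies on the wall $i_l$ and on no other wall.

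For $h$ supported near $p_0$, define
$$f_t^\sigma(c)=\int h(p)\,R_\sigma(ip)\,\exp\big(i\sigma p\cdot c-i\tau p\cdot y+i\tau te^{-E_{ip}}\big)\,dp .$$
As $\tau\to\infty$, this packet concentrates on $\tau\sigma(y+tv(\operatorname{supp}h))$. The free group $e^{i\tau t'T_1^0}$ maps $f^\sigma_t$ to $f_{t+t'}^\sigma$. We first fix a small $\epsilon>0$, and then take $\operatorname{supp}h$ small depending on $\epsilon$. The symbol $\approx$ denotes equality up to $o(1)$ in $\mathcal H$ as $\tau\to\infty$.

*Between two bounces.* For $t_l+\epsilon\leq t\leq t_{l+1}-\epsilon$, the packet $f_t^{\sigma_l}$ concentrates on $\tau$ times a compact subset of $\mathcal C$. Divide this interval into finitely many short pieces and apply Step 3 with the first pair. We find that the evolution generated by $T$ carries $f^{\sigma_l}_{t_l+\epsilon}$ to $f^{\sigma_l}_{t_{l+1}-\epsilon}$, up to $o(1)$.

*At a bounce.* Let $i=i_l$. Step 3 applies to the second pair, with a value of $d$ independent of $\epsilon$. If $4C_0\epsilon\leq d$, then
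$$e^{2i\epsilon\tau T}f^{\sigma_{l-1}}_{t_l-\epsilon}\approx e^{2i\epsilon\tau T'}f^{\sigma_{l-1}}_{t_l-\epsilon}\approx e^{2i\epsilon\tau T'}\Omega^{(i)}_-f^{\sigma_{l-1}}_{t_l-\epsilon}=\Omega_-^{(i)}f^{\sigma_{l-1}}_{t_l+\epsilon}=\Omega_+^{(i)}f^{\sigma_l}_{t_l+\epsilon}\approx f^{\sigma_l}_{t_l+\epsilon}.$$
The second equality follows from (5.11) and $R_{s_i\sigma}(\lambda)=R_{s_i}(\sigma\lambda)R_\sigma(\lambda)$. The last two approximations follow from (5.2). Indeed, when the packet in question is evolved freely for a time $t'$, backwards for $\Omega^{(i)}_-$ and forwards for $\Omega^{(i)}_+$, it stays at a distance of order $\tau+|t'|$ from the wall.

*At the two ends.* For the same reason, $\Omega_-f^1_{t_1-\epsilon}\approx f^1_{t_1-\epsilon}$ and $\Omega_+f^{\sigma_*}_{t_L+\epsilon}\approx f^{\sigma_*}_{t_L+\epsilon}$.

Combining these relations with $T\Omega_\pm=\Omega_\pm T_1^0$, we obtain $\Omega_-f_0^1\approx\Omega_+f_0^{\sigma_*}$. But by Step 1,
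$$\|\Omega_-f_0^1-\Omega_+f_0^{\sigma_*}\|^2=(2\pi)^r\int|h(p)|^2\,|\mathsf r(p)-R_{\sigma_*}(ip)|^2\,dp ,$$
and this does not depend on $\tau$. Hence $\mathsf r(p)=R_{\sigma_*}(ip)$ almost everywhere near $p_0$, which was arbitrary. ∎

### 5.5. Proof of Theorem 1.1

Part (i) is the content of Propositions 4.1 and 4.2.

For (ii), define $\hat u(p)\in\mathfrak F$ by
$$\Omega_+^*u=\int_{\mathcal C}e^{ip\cdot c}\,\hat u(p)\,\frac{dp}{(2\pi)^r}.$$
By Propositions 5.1 and 5.3 and formula (4.2), the map $u\mapsto\hat u$ is the required isomorphism. The fibres are irreducible by Lemma 2.1, and inequivalent by (W2).

We turn to (iii) and (iv). Fix $p_0\in\mathcal C$ and $\beta>0$. Consider the wedges formed by the points $\lambda=x\pm ip$, where $p$ is close to $p_0$ and $x$ is small, with direction close to that of $p_0$.

We have $|\operatorname{Im}\sqrt{\lambda\cdot\lambda}|\leq|p|$, and hence $\operatorname{Re}\sqrt{\lambda\cdot\lambda}\geq|x\cdot p|/|p|$. For small $x$, the number $b(x)$ is the largest length of a projection of $x$ on a wall. Therefore $\operatorname{Re}\sqrt{\lambda\cdot\lambda}-b(x)\geq\epsilon|x|$ on narrow enough wedges, for some $\epsilon>0$. These wedges lie in $\mathcal U$. By (5.8) and the bound on (5.7), the norm of $\Psi_\lambda$ in $e^{\beta|c|}\mathcal H$ is $O(|x|^{-2-r/2})$ on them.

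A holomorphic function of polynomial growth in a wedge is, locally, an iterated derivative of one which is continuous up to the edge. It thus has a distributional boundary value, and this value can be computed along the curves $zp$. Proposition 5.4 identifies the boundary values of $\Psi_\lambda$.

Near $ip_0$, the functions $\Psi_\lambda$ and $R_{\sigma_*}(\lambda)\Psi_{\sigma_*\lambda}$ are holomorphic on opposite wedges, because $-\sigma_*$ preserves $\mathcal C$. Their boundary values agree by (5.10) and the identity $R_{\sigma_*}(\lambda)R_{\sigma_*}(\sigma_*\lambda)=1$. The distributional edge-of-the-wedge theorem [Ru] gives a common holomorphic extension near $ip_0$. It applies to Hilbert space valued functions, since the neighbourhood it provides depends only on the wedges. The same argument works near $-ip_0$.

This continues $\Psi_\lambda$ and proves (iv) for primary states. The equation $T_t\Psi_\lambda=e^{-tE_\lambda}\Psi_\lambda$ persists by analytic continuation. The operators $K_n$ and $\widetilde K_n$ are bounded on $e^{\beta|c|}\mathcal H$, so both conclusions pass to the descendants.

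Finally, for $h\in C_c^\infty(\mathcal C)$ we now have $\Omega_+\int h(p)e^{ip\cdot c}dp=\int h(p)\Psi_{ip}\,dp$. Apply the operators $K_n$ and $\widetilde K_n$, and pair with $u\in e^{-\beta|c|}\mathcal H$. For almost every $p$ this gives
$$\langle\Psi_{ip,\nu,\tilde\nu},u\rangle=\big\langle\mathcal Q_{p,\nu}\otimes\widetilde{\mathcal Q}_{p,\tilde\nu},\hat u(p)\big\rangle_{\mathfrak F},\tag{5.13}$$
where the tilde replaces $\varphi_n$ by $\varphi_{-n}$. By Lemma 2.1, the integrand of (1.1) is $\langle\hat u(p),\hat u'(p)\rangle_{\mathfrak F}$. So (1.1) follows from (ii). ∎

## 6. Proof of the bootstrap formula

### 6.1. Decomposition of correlation functions

In this subsection $\mathfrak g$ is arbitrary, and $\Delta_j=\Delta_{\alpha_j}$. For an admissible pair and $0<|z|<1$, put
$$U_{12}(z)=\mathcal A\big(V_{\alpha_1}(0)V_{\alpha_2}(z)\big).$$
By Lemma 3.1(i), this state is $O(e^{(\alpha_1+\alpha_2-Q)\cdot c}\eta^b)$ for every $b$. Admissibility then places it in $e^{-\beta|c|}\mathcal H$ for some $\beta>0$. The same is true if currents are added, or if the fields are replaced by chiral descendants.

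We use the sphere correlation functions of [CRV], with Lebesgue measure $dc$ for the zero mode and vertex operators normalised in the flat metric. The two hemispheres are independent conditionally on the field on the unit circle. As in [GKRV1], this gives, for $|z|<\rho<1$ and small $\lambda\in\mathcal C$,
$$\langle\Psi_\lambda,U_{12}(z)\rangle=\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{Q+\lambda}(\infty)\rangle=|z|^{2(\Delta_{Q+\lambda}-\Delta_1-\Delta_2)}\,C(\alpha_1,\alpha_2,Q+\lambda),$$
$$\langle V_{\alpha_1}(0)V_{\alpha_2}(z)V_{\alpha_3}(1)V_{\alpha_4}(\infty)\rangle=\rho^{2(\Delta_3+\Delta_4-\Delta_1-\Delta_2)}\,\langle U_{43}(\rho),U_{12}(z/\rho)\rangle.\tag{6.1}$$
In (6.1) we have also used covariance under dilations.

By Theorem 1.1(iii), the first identity continues $C(\alpha_1,\alpha_2,Q+\lambda)$ analytically to $\lambda\in\pm i\mathcal C$. This function is positive for small $\lambda\in\mathcal C$. It is therefore nonzero at almost every point of $\pm i\mathcal C$.

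By gluing, $T_tU_{12}(z)=e^{-2t(\Delta_1+\Delta_2)}U_{12}(e^{-t}z)$. Moreover, rotating $z$ amounts to rotating $\varphi$, and $\Omega_+$ commutes with rotations. It follows that
$$\widehat{U_{12}(z)}(p)=|z|^{2(\Delta_{Q+ip}-\Delta_1-\Delta_2)}\sum_{l,\tilde l\geq0}z^l\bar z^{\tilde l}\,C^{12}_{l\tilde l}(p),\qquad C^{12}_{l\tilde l}(p)\in\mathcal F_l\otimes\widetilde{\mathcal F}_{\tilde l}.\tag{6.2}$$
By (5.13), the coordinates of $C^{12}_{l\tilde l}(p)$ are the analytically continued three-point functions of descendants. Since $\overline{\Psi_{ip}}=\Psi_{-ip}$, we have $C^{12}_{00}(p)=C(\alpha_1,\alpha_2,Q-ip)$. Applying Theorem 1.1(ii) to (6.1) gives the following.

**Proposition 6.1.** *For any $\mathfrak g$, any two admissible pairs and $0<|z|<1$, the four-point function equals*
$$\int_{\mathcal C}|z|^{2(\Delta_{Q+ip}-\Delta_1-\Delta_2)}\sum_{l,\tilde l\geq0}z^l\bar z^{\tilde l}\,\big\langle C^{43}_{l\tilde l}(p),C^{12}_{l\tilde l}(p)\big\rangle\,\frac{dp}{(2\pi)^r}.$$
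*The sum and the integral converge absolutely.*

### 6.2. Conformal blocks and bootstrap

Let $\mathfrak g=\mathfrak{sl}_N$. Realise $\mathfrak a$ as the hyperplane of vectors with zero sum in $\mathbb R^N$, with $e_i=\varepsilon_i-\varepsilon_{i+1}$. We treat $\alpha_2=\kappa\omega_1$. For $\kappa\omega_{N-1}$, apply the map $\varepsilon_k\mapsto-\varepsilon_{N+1-k}$, which permutes the screening operators, to the formulas below.

The Ward identities simplify when a free boson is added in the direction orthogonal to $\mathfrak a$. This device is familiar from work on the AGT relation [AGT, FL2, Neg]. Let $\mathcal F'$ be the Fock space of the extra boson, and set
$$\alpha'=\frac\kappa N\sum_k\varepsilon_k,\qquad G'(z)=\exp\Big(\sum_{n\geq1}\alpha'\cdot\varphi_nz^n\Big).$$
Then $\alpha_2+\alpha'=\kappa\varepsilon_1$. We regard $G'(z)$ as a vector in the completed Fock module of weight $\alpha'$.

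Let $J^1,\dots,J^N$ be the coordinates of the field $J$, and put $\mathsf d=(\frac\gamma2+\frac1\gamma)\partial$. The Miura transform
$$:\!(\mathsf d-J^1)(\mathsf d-J^2)\cdots(\mathsf d-J^N)\!:\;=\sum_{s=0}^NZ^{(s)}\,\mathsf d^{N-s}$$
defines vectors $Z^{(1)},\dots,Z^{(N)}\in\mathcal W\otimes\mathcal F'$ [FLu]. We need two of their properties.

(a) The field $J^1$ occurs at most linearly and is never differentiated. Hence, in the module of weight $\kappa\varepsilon_1$, the series $Z^{(s)}(y)1$ has at most a simple pole.

(b) The top degree terms are, up to sign, the elementary symmetric polynomials. Their gradients are independent at every regular point of $\mathfrak a$. The proof of Lemma 2.1 therefore applies to the module of weight $Q+ip+\alpha'$: for almost every $p$, only constants are annihilated by all the $Z^{(s)}_n$ with $n>0$.

Let $\theta_s$ be the eigenvalue of $Z_0^{(s)}$ on the vector $1$ of weight $\alpha_1$. For $G$ in the completion $\prod_l\mathcal F_l$ of $\mathcal F^{Q+ip}$, consider the equations
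$$Z_n^{(s)}\big(G\otimes G'(z)\big)=z^n\big(Z_0^{(s)}-\theta_s\big)\big(G\otimes G'(z)\big),\qquad n\geq1,\quad1\leq s\leq N.\tag{6.3}$$
By (b) and induction on the level, a solution is determined by its constant term, for almost every $p$.

**Lemma 6.2.** *For almost every $p$, the vector (6.2) satisfies (6.3) in its first tensor factor. It satisfies the same equations, with $\bar z$ in place of $z$, in its second factor.*

*Proof.* By homogeneity we may assume $|z|<e^{-1}$. Write $U=U_{12}(z)$, and let $W\in\mathcal W\cap\mathcal F_s$. Consider the $\mathcal H$-valued function
$$y\mapsto\mathcal A\big(W(y)V_{\alpha_1}(0)V_{\alpha_2}(z)\big).$$
By Propositions 4.1 and 4.2, it is meromorphic on $\mathbb D$, with poles only at $0$ and $z$. Its transform has the following two properties.

1. On $e^{-1}<|y|<1$, its Laurent series is $\sum_ny^{-n-s}W_n\hat U$. This follows from the definition of $K_n$ and Proposition 5.1.
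2. Its Laurent series at $0$ is the image of the series $W(y)1$, computed in $\mathcal F^{\alpha_1}$, under a linear map which is independent of $W$ and sends $1$ to $\hat U$. The same holds at $z$, with the series $W(y-z)1$ computed in $\mathcal F^{\alpha_2}$. This is (4.4).

For $W'\in\mathcal F'$, the function $W'(y)G'(z)$ has the same properties, with weights $0$ and $\alpha'$. Indeed, it is computed by replacing the field of the extra boson by $\sum_{n\geq1}n\varphi_ny^{n-1}-\frac{\alpha'}{2(y-z)}$.

The two properties are preserved under tensor products, level by level. They thus hold for
$$\Phi(y)=\sum_ny^{-n-s}Z_n^{(s)}\big(\hat U\otimes G'(z)\big).$$
By (a), the function $y^s(y-z)\Phi(y)$ is holomorphic on $\mathbb D$. Its value at $0$ is $-z\theta_s\,\hat U\otimes G'(z)$. Comparing Laurent coefficients, we see that $\hat U\otimes G'(z)$ is annihilated by $Z^{(s)}_n-zZ^{(s)}_{n-1}$ for $n\geq2$, and by $Z_1^{(s)}-zZ_0^{(s)}+z\theta_s$. These relations are equivalent to (6.3).

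The antiholomorphic currents give the statement for the second factor. ∎

Since $C_{00}^{12}(p)\neq0$ almost everywhere, the lemma shows that (6.3) has a solution with constant term $1$ for almost every $p$. This solution is unique, and has the form $G^{12}(z)=\sum_lz^lG_l^{12}$ with $G_l^{12}\in\mathcal F_l$. It is the normalised chiral three-point block: it is computed from the W-algebra alone, by linear algebra at each level. Using uniqueness in both tensor factors, we get the holomorphic factorisation
$$C^{12}_{l\tilde l}(p)=C(\alpha_1,\alpha_2,Q-ip)\;G_l^{12}\otimes\widetilde G^{12}_{\tilde l}.\tag{6.4}$$
Define $G^{43}$ in the same way from the pair $(\alpha_4,\alpha_3)$. The **conformal block** is
$$\mathcal B_p(z)=\sum_{l\geq0}z^l\langle G_l^{43},G_l^{12}\rangle=\sum_{l\geq0}z^l\sum_{|\nu|=|\nu'|=l}\langle G_l^{43},\mathcal Q_{p,\nu}\rangle\,F_p^{-1}(\nu,\nu')\,\langle\mathcal Q_{p,\nu'},G_l^{12}\rangle.\tag{6.5}$$

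*Proof of Theorem 1.2.* For each fixed $z$, the vector (6.2) lies in $\mathfrak F$ for almost every $p$. Apply this along a sequence $|z|\uparrow1$. By (6.4) and the non-vanishing of $C$, for almost every $p$ we have $\sum_l\rho^{2l}\|G_l^{12}\|^2<\infty$ for all $\rho<1$. The same holds for $G^{43}$. By Cauchy–Schwarz, the series (6.5) converges for $|z|<1$.

Now insert (6.4) in Proposition 6.1, and use $\overline{C(\alpha_4,\alpha_3,Q-ip)}=C(\alpha_4,\alpha_3,Q+ip)$. The double sum over $l$ and $\tilde l$ becomes $\mathcal B_p(z)\mathcal B_p(\bar z)$ times the two structure constants. This is the stated formula. ∎
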